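\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Opers and Nahm pole solutions of the twisted Bogomolny equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the correspondence, predicted by Gaiotto and Witten, between opers and Nahm pole solutions with knot singularities of the three-dimensional reduction of the Kapustin--Witten equations. The gauge group is any compact simple group of adjoint type. We treat compact Riemann surfaces for every twisting angle, and the plane, with complex symmetry breaking, for every nonzero angle. As an application, we count the solutions on the half-space.
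\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $U$ be a compact simple Lie group of adjoint type, and $G$ its complexification, with Lie algebra $\fg$. Let $\Sigma$ be a compact connected Riemann surface with a metric $e^{2\sigma}|dz|^2$, or the Euclidean plane $\C$. Give $M=\Sigma\times(0,\infty)_y$ the product metric, and fix $\beta\in(-\frac\pi2,\frac\pi2)$.

Consider a connection $\nabla$ on a principal $U$-bundle over $M$, a one-form $\phi=\phi_zdz+\phi_{\bar z}d\bar z$ with values in the adjoint bundle, and a Hermitian section $\Phi$ of the complexified adjoint bundle. Put
\begin{equation*}
\D_1=2(\cos\beta\,\nabla_{\bar z}-\sin\beta\,\phi_{\bar z}),\quad
\D_2=2(\sin\beta\,\nabla_{z}+\cos\beta\,\phi_{z}),\quad
\D_3=\nabla_y+\Phi .
\end{equation*}
In a unitary frame $\D_j=\xi_j+\A_j$, where
\begin{equation*}
\xi_1=2\cos\beta\,\pa_{\bar z},\qquad \xi_2=2\sin\beta\,\pa_z,\qquad \xi_3=\pa_y .
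\end{equation*}
The $\A_j$ are arbitrary $\fg$-valued functions, and they determine the fields. Set $\D_j^\dagger=\bar\xi_j-\A_j^*$, $m_1=m_2=e^{-2\sigma}$ and $m_3=1$. The \emph{twisted extended Bogomolny equations} are
\begin{equation}\label{EBE}
[\D_i,\D_j]=0,\qquad \Omega:=\sum_{j=1}^3m_j[\D_j,\D_j^\dagger]=0 .
\end{equation}
Gaiotto and Witten \cite{GW} obtained them by dimensional reduction from the Kapustin--Witten equations. The angle $\beta$ encodes the Kapustin--Witten parameter $t$, and $\beta=0$ gives $t=1$.

In Witten's approach to the Jones polynomial and Khovanov homology \cite{Wi}, the fields have a Nahm pole along $y=0$, modified along a knot; see \cite{MW} for the analysis of this boundary condition. Parallel strands of the knot become finitely many points of $\Sigma$, labelled by representations of the Langlands dual group. Gaiotto and Witten predicted that the resulting solutions of \eqref{EBE} are classified by opers, singular but without monodromy at these points. On $\Sigma=\C$, with $\beta\ne0$ and complex symmetry breaking, the opers should have an irregular singularity at infinity, and the solutions should be counted by the Gaudin model. Their derivation of the Jones polynomial starts from this classification. The main results towards it are the following.

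\begin{theorem}[He--Mazzeo \cite{HM1,HM2,HM3}]
Let $\Sigma$ be compact of genus at least two, let the gauge group be $SU(n)$, and consider solutions which approach an irreducible flat connection as $y\to\infty$. For $\beta=0$, Nahm pole solutions with knots correspond to stable Higgs bundles with a line subbundle having prescribed vanishing data. For $\beta\neq0$, Nahm pole solutions without knots correspond to opers.
\end{theorem}

To state the boundary condition at a knot one needs a model solution. For $\beta=0$ it was found by Witten \cite{Wi} for $SU(2)$, and studied by Mikhaylov \cite{Mi} for general groups through the open Toda chain. Dimakis \cite{Di} constructed twisted models for $SU(2)$ by a continuity method. On the plane, the untwisted $SU(2)$ equations were investigated by Taubes \cite{Ta} and, with real symmetry breaking, by Sun \cite{Su}. To our knowledge, the prediction has remained open for general groups, and on the plane in the twisted case with complex symmetry breaking.

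\subsection{Main results}
Choose Chevalley generators $e_i$, $f_i=e_i^*$, $\check\alpha_i$ of $\fg$. Let $\alpha_i$ be the simple roots, $B=TN$ the Borel subgroup, $\fb$ its Lie algebra, and $N^-$ the opposite unipotent group. Define $\check\rho$ by $\alpha_i(\check\rho)=1$, and write $2\check\rho=\sum w_i\check\alpha_i$, so that $w_i>0$. For a dominant coweight $\ell$ put
\begin{equation*}
\ell_i=\alpha_i(\ell),\qquad F_\ell(z)=\sum_i\sqrt{w_i}\,z^{\ell_i}f_i,\qquad F=F_0 .
\end{equation*}

Set $\lambda=2\sin\beta$. The commutation relations in \eqref{EBE} say that the $\D_j$ are pulled back from a holomorphic $G$-bundle $P$ on $\Sigma$ with a $\lambda$-connection. In other words, there are local \emph{holomorphic frames} in which
\begin{equation*}
\D_1=\xi_1,\qquad \D_2=\xi_2+\vp(z),\qquad \D_3=\pa_y,
\end{equation*}
with $\vp$ holomorphic. The reduction to $U$ is then a Hermitian metric $H$ on the pull-back of $V=\ad P$, locally of the form $g^*g$ with $g\in G$. We call such a metric a \emph{$G$-metric}. The last equation of \eqref{EBE} becomes an equation $\Omega_H=0$ for $H$. For two Hermitian metrics we write $d(H,K)=|\log(K^{-1}H)|$ for their pointwise Riemannian distance.

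Our first theorem provides the models. On $\C\times(0,\infty)$ let
\begin{equation*}
R=(|z|^2+y^2)^{\frac12},\qquad
\D^\ell=(\xi_1,\ \xi_2+F_\ell,\ \pa_y),\qquad b_\ell=y^{\check\rho}R^{\ell},\qquad K_\ell=b_\ell^*b_\ell .
\end{equation*}

\begin{theorem}\label{thm1}
For every $\beta$ and every dominant coweight $\ell$, there is a unique $G$-metric $H_\ell$ for $\D^\ell$ such that $\Omega_{H_\ell}=0$, and $d(H_\ell,K_\ell)$ is bounded and tends to zero at every boundary point $(z,0)$ with $z\neq0$. It is invariant, up to gauge, under dilations and rotations, and $d(H_\ell,K_\ell)\le C(y/R)^{1/2}$.
\end{theorem}

By \emph{knot data} we mean a dominant coweight $\ell(p)$ for each $p\in\Sigma$, equal to zero outside a finite set of \emph{knots}. An \emph{oper} with these data is a pair $(P,\D_2)$ with a holomorphic reduction to $B$, subject to the following condition. Near each $p$, in a coordinate centred at $p$, the reduction has a holomorphic frame in which
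\begin{equation}\label{normal}
\vp-F_{\ell(p)}\ \text{ takes values in }\fb .
\end{equation}
We call such a frame \emph{normal}. A solution of \eqref{EBE} is \emph{admissible} if it is asymptotic to the models as $y\to0$, and $\Phi\to0$ as $y\to\infty$. The precise conditions are in Definition \ref{admissible}, and stability is recalled in Section 2.2.

\begin{theorem}\label{thm2}
Let $\Sigma$ be compact. For every $\beta$ and all knot data, gauge equivalence classes of admissible solutions correspond bijectively to isomorphism classes of semistable opers. If $\beta\ne0$, every oper is semistable. If the oper is polystable, the solution converges as $y\to\infty$ to a solution of Hitchin's equations on $\Sigma$.
\end{theorem}

An oper on $\C$ has a canonical normal frame away from the knots (Section 2.2). We call the oper \emph{bounded at infinity} if $\vp$ is bounded near $\infty$ in this frame. Its \emph{leading term} is then the conjugacy class of the semisimple part of $\vp(\infty)$.

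\begin{theorem}\label{thm3}
Let $\Sigma=\C$ and $\beta\neq0$. For all knot data, gauge equivalence classes of admissible solutions correspond bijectively to isomorphism classes of opers bounded at infinity. Suppose the leading term is represented by $c\in\operatorname{Lie}T$. Then, as $y\to\infty$, the solution converges to the constant solution $(\A_1,\A_2,\A_3)=(0,c,0)$, smoothly up to gauge on balls of any fixed radius, uniformly in $z$.
\end{theorem}

Thus $\phi_z$ tends to $\frac12c\cos\beta$, and $c$ is the complex symmetry breaking parameter. It need not be regular, and it may vanish. Let $V_\ell$ be the irreducible representation of the Langlands dual Lie algebra with highest weight $\ell$.

\begin{corollary}\label{cor1}
Let $\Sigma=\C$, $\beta\ne0$, and let $c$ be regular. Place knots at $z_1,\dots,z_n$. Up to gauge, the number of admissible solutions with parameter $c$ is at least one and at most $\prod_a\dim V_{\ell(z_a)}$. The upper bound is attained for generic $(z_1,\dots,z_n,c)$.
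\end{corollary}

For $U=SO(3)$ and knots of charges $k_a$ this is the number $\prod(k_a+1)$ expected in \cite{GW}. We do not treat real symmetry breaking, where $\Phi$ has a nonzero limit.

When $\beta=\frac\pi4$, the equation $\Omega_H=0$ is the harmonic metric equation for a flat bundle on the noncompact manifold $M$. Our method comes from the study of that equation by Wu and Zhang \cite{WZ}. They solve Dirichlet problems on an exhaustion, following Donaldson \cite{Do92} and Mochizuki \cite{Mo20}, and control $s=\log(K^{-1}H)$ by an exact identity for the pairing of the equation with $s$. Lemma \ref{key} is a pointwise version of their identity for every $\beta$. It yields the zeroth order estimate, uniqueness, and the decay of $\Phi$.

The zeroth order estimate comes here from a barrier vanishing at $y=0$. Comparison with barriers was used for \eqref{EBE} in \cite{HM1,HM2}, and earlier for singular harmonic maps by Weinstein \cite{We}. We exploit the fact that $y^{1/2}$ and $(y/R)^{1/2}$ absorb errors almost as large as the individual terms of the equation. Crude reference metrics therefore suffice, even at the knots, and no asymptotic expansions are needed.

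\subsection{Organization}
Section 2 contains the boundary conditions, the notion of stability, and the basic identity and estimates. In Section 3 we solve the Dirichlet problem, prove Theorem \ref{thm1}, and construct a solution from an oper. In Section 4 we recover the oper from a solution, prove uniqueness, and deduce Theorems \ref{thm2}, \ref{thm3} and Corollary \ref{cor1}.

\section{Preliminaries}
\subsection{Boundary conditions}
Using Theorem \ref{thm1}, write
\begin{equation*}
H_\ell=g_\ell^*g_\ell,\qquad g_\ell=e^{\eta_\ell}b_\ell,
\end{equation*}
with $\eta_\ell$ a bounded Hermitian $\fg$-valued function. The proof of that theorem does not use the present subsection. For $\ell=0$ one has $g_0=y^{\check\rho}$, and the model is the tilted Nahm pole
$(\A_1,\A_2,\A_3)=(0,\,F/y,\,-\check\rho/y)$.

\begin{defn}\label{admissible}
A smooth solution of \eqref{EBE} is \emph{admissible} if it satisfies the following two conditions.
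\begin{enumerate}
\item[(A1)] For each $p\in\Sigma$ there are a coordinate disc centred at $p$, numbers $y_0>0$ and $\epsilon\in(0,1)$, and a unitary frame over the product of the disc with $(0,y_0)$, in which
\begin{equation*}
\D_j=\hat g\,\D_j^{\ell(p)}\hat g^{-1}+O(y^{\epsilon-1}),\qquad \hat g(z,y)=g_{\ell(p)}(z,e^{-\sigma(z)}y).
\end{equation*}
If $\Sigma=\C$, the coordinate is $z-p$, and for $p$ outside a compact set the radius, $y_0$, $\epsilon$ and the implied constant are independent of $p$.
\item[(A2)] The function $\sup_\Sigma|\Phi(\cdot,y)|$ is bounded on $[\delta,\infty)$ for every $\delta>0$, and tends to zero as $y\to\infty$.
\end{enumerate}
\end{defn}
If $y=R\sin\psi$, the error in (A1) is $O(R^{\epsilon-1}\psi^{\epsilon-1})$, as in \cite{MW,HM2}.

\subsection{Opers and stability}
We use the Drinfeld--Sokolov normal form \cite{DS}; see also \cite[Chapter 4]{Fr}. Suppose that $\vp-F$ is $\fb$-valued. Then there is a unique holomorphic $N$-valued gauge transformation after which $\vp-F$ takes values in $\ker\ad F^*$. This transformation is polynomial in $\vp$ and its derivatives. On $\Sigma=\C$ it gives the canonical frame mentioned above.

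Let $\Sigma$ be compact. A vector bundle of degree zero with a $\lambda$-connection is \emph{semistable} (respectively \emph{stable}) if every nonzero proper invariant holomorphic subbundle has degree $\le0$ (respectively $<0$). It is \emph{polystable} if it is a direct sum of stable bundles of degree zero. We apply these terms to an oper through $V=\ad P$. If $\lambda\neq0$, an invariant subbundle carries a holomorphic connection and has degree zero, so semistability is automatic.

For any Hermitian metric $H$ on the pull-back of such a bundle, let $\D_j^H$ be the operator equal to $\D_j^\dagger$ in $H$-unitary frames. Put
\begin{equation*}
\Omega_H=\sum m_j[\D_j,\D_j^H],\qquad \Phi_H=\tfrac12(\D_3-\D_3^H).
\end{equation*}
Both are self-adjoint, and their norms are always taken with respect to $H$. In a holomorphic frame $\Phi_H=-\frac12H^{-1}\pa_yH$. In a unitary frame
\begin{equation}\label{omega}
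\Omega_H=-\sum m_j\big(\xi_j\A_j^*+\bar\xi_j\A_j+[\A_j,\A_j^*]\big).
\end{equation}
For metrics independent of $y$, the equation $\Omega_H=0$ is equivalent to Hitchin's equations. We use the theorem that every stable bundle of degree zero with a $\lambda$-connection on $\Sigma$ has such a metric \cite{Hi,Si,Mo09}.

\begin{proposition}\label{semistable}
Let $\Sigma$ be compact. If $\Omega_H=0$ and $\Phi_H$ is bounded for $y\geq1$, then $V$ is semistable.
\end{proposition}
\begin{proof}
Let $S\subset V$ be invariant. In a unitary frame adapted to $S$, each $\A_j$ is block upper triangular, with off-diagonal block $b_j$. By \eqref{omega}, $\Omega_{H|_S}=\sum m_jb_jb_j^*$. Taking the trace gives $\Delta\log|e|_H^2\geq0$ for every local holomorphic frame $e$ of $\det S$. Hence
\begin{equation*}
\frac{d}{dy}\int_\Sigma\pa_y\log|e|_H^2\geq4\pi\deg S .
\end{equation*}
The integrand is globally defined and bounded by $C|\Phi_H|$. Therefore $\deg S\le0$.
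\end{proof}

\subsection{An identity and two estimates}
Note that $\sum m_j\xi_j\bar\xi_j=\Delta$, and that $\sum m_j|\xi_jf|^2=|\nabla f|^2$ for real $f$. Let $\Theta(x)=(e^x-1)/x$, with $\Theta(0)=1$. The next lemma adapts the key identity of \cite[Section 3]{WZ}, which uses the functional calculus of \cite{Si}.

\begin{lemma}\label{key}
Let $H$ and $K$ be Hermitian metrics, and $h=K^{-1}H=e^s$. In a $K$-orthonormal eigenbasis of $s$, with eigenvalues $\mu_a$,
\begin{equation}\label{key1}
\tfrac12\Delta|s|^2=\tr\big(s(\Omega_H-\Omega_K)\big)+\sum_{j,a,b}m_j\Theta(\mu_b-\mu_a)\,|(\D_j^Ks)_{ab}|^2 .
\end{equation}
Consequently
\begin{align}
\Delta\,d(H,K)&\geq-|\Omega_H|-|\Omega_K|\quad\text{as distributions},\label{key2}\\
\tfrac12\Delta|s|^2&\geq4(|\Phi_H|-|\Phi_K|)^2-|s|(|\Omega_H|+|\Omega_K|).\label{key3}
\end{align}
\end{lemma}
\begin{proof}
We have $\D_j^H=\D_j^K+h^{-1}\D_j^Kh$, so
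\begin{equation}\label{difference}
\Omega_H-\Omega_K=\sum m_j\D_j(h^{-1}\D_j^Kh).
\end{equation}
Moreover $(h^{-1}\D_j^Kh)_{ab}=\Theta(\mu_b-\mu_a)(\D_j^Ks)_{ab}$. In particular $\tr(sh^{-1}\D_j^Kh)=\frac12\bar\xi_j|s|^2$. Multiply \eqref{difference} by $s$, take the trace, and use the Leibniz rule together with $(\D_js)^*=\D_j^Ks$. This gives \eqref{key1}.

The endomorphism $s$ is self-adjoint for both metrics. So the trace in \eqref{key1} is at least $-|s|(|\Omega_H|+|\Omega_K|)$. By the Cauchy--Schwarz inequality, the terms with $a=b$ sum to at least $|\nabla|s||^2$. Computing the Laplacian of $(|s|^2+\delta)^{1/2}$ and letting $\delta\to0$ gives \eqref{key2}.

For \eqref{key3}, keep only the terms with $j=3$. The matrices $X=\Phi_K$ and $Y=h^{1/2}\Phi_Hh^{-1/2}$ are Hermitian, and $|Y|=|\Phi_H|$. With $x=\mu_b-\mu_a$,
\begin{equation*}
\Theta(x)(\D_3^Ks)_{ab}=2(X_{ab}-e^{x/2}Y_{ab}).
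\end{equation*}
The average of the $(a,b)$ and $(b,a)$ terms in \eqref{key1} is therefore
\begin{equation*}
x\coth\tfrac x4\,|X_{ab}-Y_{ab}|^2+x\tanh\tfrac x4\,|X_{ab}+Y_{ab}|^2\geq4|X_{ab}-Y_{ab}|^2 .\qedhere
\end{equation*}
\end{proof}

If $H$ is a solution, so is $H(z,y+t)$. Applying \eqref{key2} to this pair, dividing by $t$ and letting $t\to0$, we see that $|\Phi_H|$ is subharmonic.

\begin{lemma}\label{maximum}
Let $f\ge 0$ be continuous and subharmonic on $\Sigma\times(y_1,\infty)$. Suppose that $f$ is bounded on each slab $y_1<y<y_2$, that $\sup_\Sigma f(\cdot,y)=o(y)$, and that $\limsup f\le A$ at all but finitely many points of $\Sigma\times\{y_1\}$. Then $f\le A$.
\end{lemma}
\begin{proof}
The maximum principle holds for bounded subharmonic functions on a slab. Indeed, points are polar, and when $\Sigma=\C$ one can subtract a small multiple of the harmonic function $|z|^2+2(y_2^2-y^2)$. So $f\le A+\frac{y-y_1}{y_2-y_1}\sup_\Sigma f(\cdot,y_2)$. Let $y_2\to\infty$.
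\end{proof}

Estimates of the following kind go back to Donaldson \cite{Do85} and Bando--Siu \cite{BS}.

\begin{lemma}\label{regularity}
\textup{(1)} On a unit ball, suppose that $\sigma$, and the coefficients $\A_j$ in a $K$-unitary frame, are bounded in every $C^k$. If $\Omega_H=0$ and $d(H,K)\le A$, then on the ball of half the radius
\begin{equation*}
\|K^{-1}H-1\|_{C^k}\le C_k\big(\sup d(H,K)+\|\Omega_K\|_{C^k}\big).
\end{equation*}
Here $C_k$ depends only on $A$ and the assumed bounds.

\textup{(2)} On a smooth compact domain, a family of metrics with fixed smooth boundary values, and with $d(H,K)$ and $|\Omega_H|$ bounded, is bounded in $C^1$.
\end{lemma}
\begin{proof}
By \eqref{difference}, in a $K$-unitary frame $h=K^{-1}H$ satisfies
\begin{equation*}
\Delta h=\sum m_j(\xi_jh)h^{-1}(\bar\xi_jh)+O(1+|\nabla h|).
\end{equation*}
Suppose there is no gradient bound. Rescale at a maximum point of $|\nabla h|$, weighted in case (1) by the distance to the boundary. The $W^{2,p}$ estimates give a nonconstant limit $h$, with $h^{\pm1}$ bounded, which solves
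\begin{equation*}
\Delta h=\sum(\xi_jh)h^{-1}(\bar\xi_jh).
\end{equation*}
It is defined on $\R^3$, or on a half-space with a constant boundary value. In the second case the distance to that value is bounded and subharmonic by \eqref{key2}, and zero on the boundary. So it vanishes, which is a contradiction.

In the first case, $\Delta h\geq0$ and $\Delta h^{-1}=\sum h^{-1}(\bar\xi_jh)h^{-1}(\xi_jh)h^{-1}\geq0$ as Hermitian forms. The averages of a bounded subharmonic function over large balls converge to its supremum. Thus the averages of $h$ tend to some $h_\infty\geq h$, and the averages of $|h-h_\infty|$ tend to zero. The averages of $h^{-1}$ then tend to $h_\infty^{-1}$, so $h^{-1}\le h_\infty^{-1}$. Hence $h=h_\infty$, which is again a contradiction.

This proves (2) and the interior gradient bound in (1). Elliptic regularity now bounds $h$ in every $C^k$. Finally, regard \eqref{difference} as a linear elliptic equation for $h-1$ with right-hand side $-\Omega_K$, and apply the Schauder estimates.
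\end{proof}

We write $u=O_*(f)$ if $|\nabla^ku|\le C_kfy^{-k}$ for all $k\geq0$. Near $y=0$, Lemma \ref{regularity} will be applied after rescaling balls of radius comparable to $y$.

\section{Dirichlet problems and existence of Nahm pole solutions}
The first proposition follows the heat flow argument of \cite{Do92} and \cite[Section 3]{WZ}.

\begin{proposition}\label{Dirichlet}
Let $M'\subset M$ be a smooth compact connected domain. Every smooth $G$-metric on $\pa M'$ extends to a $G$-metric on $M'$ with $\Omega_H=0$.
\end{proposition}
\begin{proof}
Choose an extension for which $\Omega$ vanishes to infinite order along $\pa M'$, by solving recursively for the normal derivatives. Starting from it, run the flow $H^{-1}\pa_tH=\Omega_H$ with fixed boundary values. By \eqref{omega} and \eqref{difference} this is a strictly parabolic equation for $G$-metrics, so it has a solution for a short time.

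For two solutions of the flow, the trace term in \eqref{key1} equals $\frac12\pa_t|s|^2$. Hence $d(H(t+\tau),H(t))$ is a subsolution of the heat equation. Letting $\tau\to0$, so is $|\Omega_{H(t)}|$. This function vanishes on $\pa M'$, so $|\Omega_{H(t)}|\le Ce^{-\delta t}$ for some $\delta>0$. Therefore $H(t)$ converges uniformly as $t$ tends to the maximal time of existence.

Lemma \ref{regularity}(2) bounds $H(t)$ in $C^1$, hence in $W^{2,p}$ for all finite $p$. Parabolic regularity bounds the higher derivatives. So the flow exists for all time, and its limit is a smooth solution.
\end{proof}

\begin{proposition}\label{exhaustion}
Let $K$ be a Hermitian metric on $V$ over $M$, and $u>0$ a smooth function with $\Delta u\le-|\Omega_K|$. Suppose that at every point $K$ lies within distance $u$ of some $G$-metric. Then there is a $G$-metric $H$ with $\Omega_H=0$ and $d(H,K)\le u$.
\end{proposition}
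\begin{proof}
In each fibre the $G$-metrics form a complete totally geodesic submanifold of the space of Hermitian metrics. So the nearest point projection $K'$ of $K$ is a smooth $G$-metric, and $d(K',K)\le u$. Exhaust $M$ by smooth compact domains $M_n$, and let $H_n$ solve the Dirichlet problem on $M_n$ with boundary values $K'$. By \eqref{key2}, $d(H_n,K)-u$ is subharmonic. It is nonpositive on $\pa M_n$, and hence on $M_n$. By Lemma \ref{regularity}(1), a subsequence converges in $C^\infty_{\rm loc}$.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm1}}}]
The operators $b_\ell\D_j^\ell b_\ell^{-1}$ have coefficients
\begin{equation*}
\A_j=-\xi_j(\log y)\check\rho-\xi_j(\log R)\ell\quad(j=1,3),\qquad
\A_2=\frac1yF_\ell\Big(\frac zR\Big)-\xi_2(\log R)\ell .
\end{equation*}
These are $O_*(1/y)$. By \eqref{omega} and $2\check\rho=\sum w_i\check\alpha_i$,
\begin{equation*}
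\Omega_{K_\ell}=\frac1{y^2}\sum_iw_i\Big(\frac{|z|^{2\ell_i}}{R^{2\ell_i}}-1\Big)\check\alpha_i+O_*\Big(\frac1{yR}\Big)=O_*\Big(\frac1{yR}\Big).
\end{equation*}
For $\ell=0$ it vanishes. On the other hand, $u=(y/R)^{1/2}$ satisfies
\begin{equation*}
\Delta u=-\Big(\frac1{4y^2}+\frac3{4R^2}\Big)u\le-\frac1{4yR}.
\end{equation*}
Proposition \ref{exhaustion}, applied with a large multiple of $u$, gives $H_\ell$ and the stated bound. Uniqueness follows from \eqref{key2} and Lemma \ref{maximum}.

For $t\in\C^*$, the map $(z,y)\mapsto(tz,|t|y)$, combined with the gauge transformation $t^{\check\rho+\ell}$, preserves the holomorphic data and $K_\ell$. By uniqueness it preserves $H_\ell$.
\end{proof}

Lemma \ref{regularity}(1) also gives
\begin{equation}\label{eta}
\eta_\ell=O_*\big((y/R)^{1/2}\big).
\end{equation}

Now fix an oper on $\Sigma$. If $\Sigma=\C$, assume that $\beta\neq0$ and that the oper is bounded at infinity. For a coordinate centred at $p$ and a normal frame, define the local model
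\begin{equation*}
L_p(z,y)=H_{\ell(p)}(z,e^{-\sigma(z)}y)=\hat g^*\hat g .
\end{equation*}
On the plane, for $p$ outside a large disc, we always use the canonical frame. Then $L_p=y^{2\check\rho}$.

\begin{lemma}\label{near}
There is a Hermitian metric $K_0$ on $\Sigma\times(0,2]$ such that, near each $p$ and for a suitable local model,
\begin{equation*}
L_p^{-1}K_0=1+O_*(y^{1/2}),\qquad \Omega_{K_0}=O_*(y^{-3/2})
\end{equation*}
in the unitary frame given by $\hat g$. On the plane the bounds are uniform near infinity.
\end{lemma}
\begin{proof}
Write $\ell=\ell(p)$. The map $\Ad(b_\ell)$ is bounded on $\fb$ over bounded sets. So \eqref{normal} and \eqref{eta} give
\begin{equation}\label{close}
\hat g\D_j\hat g^{-1}=\hat g\D_j^\ell\hat g^{-1}+O_*(1).
\end{equation}
The horizontal derivatives of $e^{-\sigma}y$ are $O(y)$. Thus the coefficients in \eqref{close} are those of the exact model at $(z,e^{-\sigma}y)$, up to $O_*(1)$, with the third one multiplied by $e^{-\sigma}$. Then \eqref{omega} gives
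\begin{equation*}
\Omega_{L_p}=e^{-2\sigma}\Omega_{H_\ell}(z,e^{-\sigma}y)+O_*(1/y)=O_*(1/y).
\end{equation*}

Next we compare local models away from the knots. Let $\ell(p)=0$. The metric induced by $L_p$ on the associated $T$-bundle is intrinsic: it gives the $f_i$-component of the one-form $\vp\,dz$ the norm $\sqrt{w_i}\,|f_i|/y$. An $N$-valued holomorphic change of frame becomes $1+O_*(y)$ after conjugation by $y^{\check\rho}$. So two such models agree up to a factor $1+O_*(y)$.

On a punctured disc about a knot, the gauge transformation $z^\ell$ turns a normal frame at the knot into a normal frame at the other points. In it, \eqref{eta} shows that $L_p$ agrees with $(e^{-\sigma}y)^{2\check\rho}$ up to a factor $1+O_*(y^{1/2})$, locally uniformly in $z\neq0$.

Cover $\Sigma$ by finitely many charts, one of which is the exterior of a disc if $\Sigma=\C$. Arrange that each knot has a neighbourhood meeting only its own chart. Let $K_0$ be the sum of the local models, weighted by a partition of unity. The first estimate follows from the comparisons above, and the second from \eqref{difference}.
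\end{proof}

To continue $K_0$ to large $y$ on the plane, we need the structure of the connection at infinity. Use the canonical frame to extend $V$ to a holomorphic bundle $\bar V$ on $\mathbb P^1$.

\begin{lemma}\label{plane}
There is a holomorphic trivialization of $P$ over $\C$ in which $\D_2=\xi_2+c$, where $c$ is constant, semisimple, and represents the leading term. The eigenbundles of $\ad c$ extend to a direct sum decomposition of $\bar V$. If $k$ is a smooth Hermitian metric on $\bar V$, then in this trivialization
\begin{equation}\label{tempered}
k(z')\le C(1+|z-z'|^2)^{\kappa}\,k(z)\qquad(z,z'\in\C)
\end{equation}
for some constants $C$ and $\kappa$.
\end{lemma}
\begin{proof}
Since $\vp$ is holomorphic at $\infty$, the operator $\D_2$ preserves each finite-dimensional space $\Gamma_m=H^0(\mathbb P^1,\bar V(m\infty))$. So the free $\C[z]$-module $\Gamma=\bigcup\Gamma_m$ is the direct sum of the generalized eigenspaces $\Gamma^\mu$ of $\D_2$. We have $[\D_2,z]=\lambda\neq0$. Hence each $\Gamma^\mu$ is a submodule, and
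\begin{equation*}
\Gamma^\mu=\C[z]\otimes\ker(\D_2-\mu),
\end{equation*}
as for any locally nilpotent operator with this commutation relation. Thus $\fg'=\bigoplus_\mu\ker(\D_2-\mu)$ is a space of sections trivializing $V$ over $\C$. As $\D_2$ is a derivation, $\fg'$ is a Lie algebra isomorphic to $\fg$. On it $\D_2$ is a semisimple derivation, that is, $\ad c$ with $c$ semisimple. This gives the trivialization.

The $\C[z]$-linear projections onto the $\Gamma^\mu$ preserve $\Gamma_m$, and $\Gamma_m$ generates $\bar V(m\infty)$ for large $m$. So these projections are endomorphisms of $\bar V$, and $c$ is a holomorphic section of $\bar V$. The surjection $\Gamma_m\to\fg$, $v\mapsto\lim_{z\to\infty}z^{-m}v$, intertwines $\D_2$ with $\ad\vp(\infty)$. Therefore the value of $c$ at $\infty$ is the semisimple part of $\vp(\infty)$. Semisimple orbits are closed, so $c$ is conjugate to this value.

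Let $v\in\fg'$. It is holomorphic and $\D_2v=[c,v]$. Since $c$ and $\vp$ are bounded near $\infty$, we get $|\nabla\log|v|_k|\le C$, uniformly in $v$. Choose sections $\omega_b$ generating $\bar V^*(m\infty)$ for some $m$. Then $(1+|z|^2)^m|v|_k^2$ is uniformly comparable to $Q=\sum|\omega_b(v)|^2$, a real polynomial of degree at most some fixed $D$. Such a polynomial satisfies
\begin{equation*}
Q(z')\le C(1+|z-z'|)^D\sup_{|w-z|\le1}Q(w).
\end{equation*}
By the gradient bound, the supremum is at most $CQ(z)$. Together with $1+|z|^2\le2(1+|z'|^2)(1+|z-z'|^2)$, this proves \eqref{tempered}.
\end{proof}

\begin{proposition}\label{existence}
Suppose that $\Sigma$ is compact and the oper is semistable, or that $\Sigma=\C$, $\beta\ne0$ and the oper is bounded at infinity. Then there is a $G$-metric $H$ which defines an admissible solution and satisfies $d(H,L_p)=O(y^{1/2})$ near each $p$.
\end{proposition}
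\begin{proof}
We first construct a Hermitian metric $K_\infty$ on $\{y\geq1\}$ with
\begin{equation}\label{far}
|\Omega_{K_\infty}|\le Cy^{-2},\qquad|\Phi_{K_\infty}|\le Cy^{-1}.
\end{equation}

If $\Sigma$ is compact, take a Jordan--H\"older filtration $0=V_0\subset V_1\subset\cdots\subset V$ by invariant subbundles, with stable quotients of degree zero. Let $k_a$ be a metric on $V_a/V_{a-1}$ with $\Omega_{k_a}=0$. Split the filtration smoothly, and put $K_\infty=\bigoplus y^{4a}k_a$. In unitary frames the off-diagonal parts of $\A_1$ and $\A_2$ are $O(y^{-2})$, together with their derivatives. So \eqref{far} follows from \eqref{omega}.

If $\Sigma=\C$, choose $k$ in Lemma \ref{plane} so that the eigenbundles of $\ad c$ are orthogonal. In the trivialization of that lemma, put
\begin{equation*}
K_\infty(z,y)=\int_\C y^{-2}\Big(1+\frac{|w-z|^2}{y^2}\Big)^{-\kappa-2}k(w)\,dA(w).
\end{equation*}
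The integral converges by \eqref{tempered}. Each derivative of order $n$ of the kernel is bounded by $C_ny^{-n}$ times the kernel. Hence $|K_\infty^{-1}\nabla^nK_\infty|\le C_ny^{-n}$. The metric $K_\infty$ is block diagonal and $\ad c$ is scalar on each block, so $c$ does not contribute to $\Omega_{K_\infty}$. This proves \eqref{far}.

Again by \eqref{tempered}, $K_\infty$ is uniformly comparable to $k$ for $1\le y\le4$. Its derivatives there are bounded in the canonical frame as well, because $c$ and $\vp$ are holomorphic at $\infty$ in that frame.

In both cases, interpolate linearly between $K_0$ and $K_\infty$ on $1\le y\le2$. We obtain a metric $K$ on $M$ with $|\Omega_K|\le Cy^{-3/2}$. For $y\le2$, $K$ is within $Cy^{1/2}$ of a $G$-metric. This persists for $y\geq2$, since \eqref{far} gives $d(K(z,y),K(z,2))\le C\log y$. Now $\Delta y^{1/2}=-\frac14y^{-3/2}$, so Proposition \ref{exhaustion} gives a solution with
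\begin{equation}\label{C0}
d(H,K)\le Cy^{1/2}.
\end{equation}
By Lemmas \ref{regularity}(1) and \ref{near}, $L_p^{-1}H=1+O_*(y^{1/2})$ near each $p$. Change the frame given by $\hat g$ by the positive square root of this endomorphism. Then \eqref{close} gives (A1) with $\epsilon=\frac12$. The same lemmas show that $\Phi_H$ is bounded on each slab $\delta\le y\le y_2$.

It remains to prove that $\Phi_H$ decays. Let $y_0$ be large. Let $W$ be a ball of radius $y_0/4$ centred at height $y_0$ if $\Sigma=\C$, and let $W=\{|y-y_0|\le y_0/4\}$ if $\Sigma$ is compact. Multiply \eqref{key3} by a cutoff function $\chi$, equal to one on $W$, supported in the set of twice the size, and with $|\Delta\chi|\le Cy_0^{-2}$. Integrating by parts and using \eqref{far} and \eqref{C0}, we find that the mean of $|\Phi_H|^2$ over $W$ is at most $C/y_0$.

Recall that $|\Phi_H|^2$ is subharmonic. On the plane, the mean value inequality gives $|\Phi_H|^2\le C/y_0$ at height $y_0$. For compact $\Sigma$, the function $\int_\Sigma|\Phi_H|^2$ is convex in $y$, so it is $O(1/y)$. The mean value inequality on small balls then gives the same pointwise bound. This proves (A2).
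\end{proof}

\section{Classification and consequences}
\subsection{From solutions to opers, and uniqueness}
\begin{proposition}\label{converse}
Let $(P,\D_2,H)$ come from an admissible solution. The vectors of $V$ whose $H$-norm stays bounded as $y\to0$ form a holomorphic bundle of Borel subalgebras, which makes $(P,\D_2)$ an oper with the given knot data. Near each $p$ there is a normal frame in which $d(H,L_p)=O(y^\epsilon)$.

If $\Sigma=\C$ and $\beta\neq0$, the oper is bounded at infinity. In the canonical frame, $d(H,y^{2\check\rho})\le Cy^\epsilon$ for small $y$, uniformly near infinity.
\end{proposition}
\begin{proof}
Fix $p$, and put $\ell=\ell(p)$ and $a(z,y)=b_\ell(z,e^{-\sigma}y)$. Then $\hat g=e^\eta a$ with $\eta$ bounded. Let $g$ be the change from a holomorphic frame to the unitary frame in (A1), so that $H=g^*g$. Put $\tilde g=e^{-\eta}g$. Then
\begin{equation}\label{E}
\tilde g\D_j\tilde g^{-1}=a\D_j^\ell a^{-1}+E_j,\qquad E_j=O(y^{\epsilon-1}).
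\end{equation}

\emph{Step 1: the vertical equation.} We use Levinson's method \cite{Le}. With $Z=(\pa_ya)a^{-1}$, equation \eqref{E} for $j=3$ reads $(\pa_y\tilde g)\tilde g^{-1}=Z-E_3$. A function $e^\zeta a$, with $\zeta$ small and $\fg$-valued, solves this equation if and only if
\begin{equation*}
\pa_y\zeta=[Z,\zeta]-\Theta(\ad\zeta)^{-1}E_3 .
\end{equation*}
Since $\ell$ is dominant, $\alpha(Z)\geq1/y$ for every positive root $\alpha$. Write the equation in integral form. For the Cartan and negative root components integrate from $0$; the kernel is at most $1$. For the positive root components integrate from $y_0$; the kernel at $t\geq y$ is at most $y/t$.

Both integrations send $O(y^{\epsilon-1})$ to $O(y^\epsilon)$, because $0<\epsilon<1$. After decreasing $y_0$, they define a contraction of a ball for the norm $\sup y^{-\epsilon}|\zeta|$, in the space of continuous functions of $(z,y)$. Hence
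\begin{equation}\label{Levinson}
\tilde g=e^\zeta a\,\gamma(z),\qquad\zeta=O(y^\epsilon),
\end{equation}
with $\gamma$ continuous and $G$-valued.

\emph{Step 2: the horizontal equations.} Change the holomorphic frame by a constant so that $\gamma(0)=1$. Near $0$ write $\gamma^{-1}=\nu_0t_0n_0$, with continuous factors in $N^-$, $T$ and $N$. Since $an_0a^{-1}=1+O(y)$,
\begin{equation}\label{Gauss}
\tilde g^{-1}=\nu_0t_0\,a^{-1}(1+O(y^\epsilon)).
\end{equation}
So for small $y$ there is a smooth decomposition $\tilde g^{-1}=\nu tn$ in $N^-TN$. As $y\to0$, we have $\nu\to\nu_0$, $ta\to t_0$ and $n\to1$ uniformly.

Conjugate \eqref{E} by $tn$ and work modulo $\fb$. The map $\Ad(n)$ fixes each $f_i$ modulo $\fb$, and $\Ad(t)$ has norm $O(y)$ on $\fg/\fb$. Therefore
\begin{align*}
\nu^{-1}\xi_1(\nu)&=O(y^\epsilon),\\
\nu^{-1}\xi_2(\nu)+\Ad(\nu^{-1})\vp&\equiv\Ad(ta)F_\ell+O(y^\epsilon)\pmod\fb .
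\end{align*}
The first line shows that $\nu_0$ is holomorphic. The second shows that $\xi_2(\nu)$ converges uniformly, and its limit must be $\xi_2(\nu_0)$. Thus
\begin{equation}\label{limit}
\nu_0^{-1}\xi_2(\nu_0)+\Ad(\nu_0^{-1})\vp\equiv\Ad(t_0)F_\ell\pmod\fb .
\end{equation}
The left side is holomorphic, so each $t_0^{-\alpha_i}z^{\ell_i}$ is holomorphic. As $t_0$ is continuous and $G$ is adjoint, $t_0$ is holomorphic.

Change the holomorphic frame by $\nu_0t_0$. Then \eqref{limit} becomes \eqref{normal}, and \eqref{Gauss} becomes $g=(1+O(y^\epsilon))\hat g$. Hence $d(H,L_p)=O(y^\epsilon)$. In this frame the vectors of bounded norm are exactly those in $\fb$. So the local reductions agree on overlaps.

\emph{Step 3: uniformity on the plane.} For $p$ outside a compact set, $\ell=0$ and the constants in Step 1 are uniform. At a fixed height $y_1<y_0$ the $\A_j$ are uniformly bounded. Solve $\xi_1g=-\A_1g$ at that height on a disc of uniform radius. This gives a holomorphic frame in which $g(\cdot,y_1)^{\pm1}$ is bounded in $W^{1,4}$. Then $\vp$ is holomorphic and bounded in $L^4$, hence bounded on a smaller disc. By \eqref{Levinson}, $\gamma^{\pm1}$ is bounded.

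Apply \eqref{limit} at each point $z_1$ of the disc, after the bounded constant change of frame that makes $\gamma(z_1)=1$. Since $\lambda\neq0$, the map $z\mapsto\gamma(z)^{-1}B\in G/B$ has bounded derivative. So $\nu_0$, $t_0$, $n_0$ and their inverses are bounded on a disc of uniform radius.

On a smaller disc, $\vp$ and its derivatives are then uniformly bounded in the normal frame. The Drinfeld--Sokolov transformation is therefore uniformly bounded, and so is the canonical form of $\vp$. A bounded $N$-valued change of frame moves $y^{2\check\rho}$ by $O(y)$. This gives the last assertion.
\end{proof}

\begin{proposition}\label{uniqueness}
Let $\Sigma$ be compact, or let $\Sigma=\C$ and $\beta\neq0$. Two admissible solutions with isomorphic opers are gauge equivalent.
\end{proposition}
\begin{proof}
Identify the opers, and let $H$, $H'$ be the two metrics. The function $f=d(H,H')$ is subharmonic by \eqref{key2}. By Proposition \ref{converse} and the comparison of local models in Lemma \ref{near}, $f$ tends to zero at every boundary point other than a knot.

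Near a knot, each metric is at bounded distance from $K_\ell$ in some coordinate and normal frame. A change of these choices moves $K_\ell$ by a bounded distance: the change of frame is bounded and $B$-valued, and $R$ changes by a bounded factor. So $f$ is bounded near the knots. On the plane, Proposition \ref{converse} also bounds $f$ for small $y$ and large $z$.

Finally $|\pa_yf|\le2|\Phi_H|+2|\Phi_{H'}|$. By (A2), $f$ is bounded on slabs and is uniformly $o(y)$. Lemma \ref{maximum} gives $H=H'$.
\end{proof}

\subsection{The correspondence and the behaviour at infinity}
\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm2}}}]
Propositions \ref{converse} and \ref{semistable} attach a semistable oper to each admissible solution, in a gauge invariant way. This map is injective by Proposition \ref{uniqueness}. It is surjective by Proposition \ref{existence}, because the vectors of bounded $L_p$-norm recover the given reduction to $B$.

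Suppose that $V$ is polystable. Then it has a metric $k$, independent of $y$, with $\Omega_k=0$. For any such $k$, the function $d(H,k)$ is subharmonic, and it is $o(y)$ by (A2). By Lemma \ref{maximum}, $\sup_\Sigma d(H(\cdot,y),k)$ is nonincreasing in $y$.

By Lemma \ref{regularity}(1), a sequence of translates of $H$ towards $y=\infty$ converges smoothly to a solution $k'$. It is independent of $y$, since $\Phi_H\to0$. Applying the monotonicity to $k'$ shows that $H(\cdot,y)\to k'$ uniformly as $y\to\infty$. The convergence is smooth by Lemma \ref{regularity}(1).
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm3}}}]
The bijection follows in the same way from Propositions \ref{existence}, \ref{converse} and \ref{uniqueness}. To study the limit, use the trivialization of Lemma \ref{plane}. The equation is then invariant under translations in $z$, and under the constant gauge transformations $g_t=e^{tc}$, $t\in\C$. So the functions
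\begin{equation*}
d\big(H(z+\tau,y),H(z,y)\big),\qquad d(g_t^*Hg_t,H)\quad(|t|\le1)
\end{equation*}
are subharmonic. By \eqref{C0} and the properties of $K_\infty$, they are $O(y^{1/2})$ on $\{y\geq3\}$, for fixed $\tau$ and $t$.

On $\{y=3\}$ the first function is at most $C\log(1+|\tau|)$. For large $\tau$ this follows from \eqref{tempered}, and for small $\tau$ from Lemma \ref{regularity}(1). The second is at most $C|t|$ there, since $|c|_H$ is bounded. Lemma \ref{maximum} extends both bounds to $\{y\geq3\}$. Differentiating the second at $t=0$, we obtain
\begin{equation}\label{growth}
d\big(H(z+\tau,y),H(z,y)\big)\le C\log(1+|\tau|),\qquad|c|_H\le C\qquad(y\geq3).
\end{equation}

Take any sequence of points with $y\to\infty$. Translate each point to the origin, and apply a constant element of $G$ so that $H=1$ there. By \eqref{growth}, (A2) and Lemma \ref{regularity}(1), a subsequence converges in $C^\infty_{\rm loc}(\R^3)$ to a solution $H_\infty$ for $\D_2=\xi_2+c_\infty$. Here $c_\infty$ is conjugate to $c$. The limit is independent of $y$ and satisfies \eqref{growth}.

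Fix $\tau$, and write $H_\infty(z+\tau)=H_\infty(z)e^{s(z)}$. Then $|s|$ is a bounded subharmonic function on $\C$, hence constant. By \eqref{key1}, $\D_js=0$ for all $j$. So $s$ is holomorphic and
\begin{equation*}
s(z)=\exp(-\lambda^{-1}z\ad c_\infty)\,s(0).
\end{equation*}
By \eqref{growth}, $s$ has polynomial growth. Since $c_\infty$ is semisimple, $s$ is constant. Thus $H_\infty(n\tau)=e^{ns}$ for all positive integers $n$, and \eqref{growth} forces $s=0$.

Therefore $H_\infty=1$, and the equation reduces to $[c_\infty,c_\infty^*]=0$. The normal elements of a semisimple $G$-orbit form one $U$-orbit. So the limit is gauge equivalent to $(0,c,0)$ with $c\in\operatorname{Lie}T$. As the sequence was arbitrary, the convergence is uniform in $z$.
\end{proof}

\subsection{Counting solutions on the half-space}
We use the following theorem of Feigin, Frenkel and Rybnikov \cite{FFR}. Let $z_1,\dots,z_n\in\C$ be distinct, let $\ell^1,\dots,\ell^n$ be dominant coweights of $G$, and let $\mu$ be regular semisimple. Consider the $G$-opers on $\mathbb P^1$ with the following properties:
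\begin{itemize}
\item at $z_a$ they have a regular singularity of type $\ell^a$ and trivial monodromy;
\item at $\infty$ they have a singularity of order two with leading term $\mu$;
\item they have no other singularities.
\end{itemize}
These opers are in bijection with the joint eigenvalues, counted without multiplicity, of the corresponding inhomogeneous Gaudin algebra on $V_{\ell^1}\otimes\cdots\otimes V_{\ell^n}$. For generic $(z_1,\dots,z_n,\mu)$ this commutative algebra acts diagonalizably, with simple spectrum.

\begin{proof}[\textup{\textbf{Proof of Corollary \ref{cor1}}}]
Divide $\D_2$ by $\lambda$ and apply a constant element of $T$. Then \eqref{normal} becomes the standard local form of an oper with a regular singularity of type $\ell(z_a)$ and trivial monodromy; see \cite[Chapter 9]{Fr}. Boundedness at infinity with leading term $c$ becomes the above condition at $\infty$, with $\mu=c/\lambda$ up to the sign convention.

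By Theorem \ref{thm3}, the admissible solutions with parameter $c$ are therefore in bijection with the joint eigenvalues of the Gaudin algebra on $\bigotimes_aV_{\ell(z_a)}$. Their number lies between one and the dimension of this space, and it equals the dimension when the spectrum is simple.
\end{proof}

\end{document}
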